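\documentclass[10pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Mb}{\overline{\mathcal{M}}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\sys}{\mathrm{sys}}
\newcommand{\Aut}{\mathrm{Aut}\,}
\newcommand{\eps}{\varepsilon}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\proof}{\noindent\textbf{Proof.} }
\newcommand{\qed}{\hfill$\Box$\medskip}

\begin{document}

\begin{center}
{\Large\textbf{Thick parts of moduli spaces, log-concavity, and the systole of random hyperbolic surfaces}}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{center}\textbf{Abstract}\end{center}

\noindent We estimate the Weil--Petersson probability that a hyperbolic surface of genus $g$ with $n$ cusps has systole at least $\eps$, for all $g$ and $n$ at once. For $\eps\le\eps_1<2\,\mathrm{arcsinh}\,1$ it equals $\exp(-(1+O(\eps))\Lambda_{g,n}\eps^2)$. The error is uniform, and $\Lambda_{g,n}$ is an explicit ratio of volumes, of order $1+n^2/(g+n)$. When $g=o(n)$ we compute the exact exponential rate in terms of Bessel functions, and in fixed genus we give an asymptotic equivalent. The proof identifies the volume of the thick part with the volume of an ample class on $\Mb_{g,n}$. The Hodge index theorem then shows that the tail of the squared systole is log-concave, which gives the upper bound. Jensen's inequality on moduli space limits this concavity, which gives the lower bound.

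\section{Introduction}

\subsection{Problem and main results}

Let $\M_{g,n}(\mathbf L)$ be the moduli space of hyperbolic surfaces of genus $g$ with $n$ labeled geodesic boundaries of lengths $\mathbf L=(L_1,\ldots,L_n)$. A boundary of length $0$ is a cusp. Let $V_{g,n}(\mathbf L)$ be its Weil--Petersson volume and $\PP_{g,n,\mathbf L}$ the associated probability measure. We omit $\mathbf L$ when it is zero. The systole $\sys(S)$ is the length of the shortest simple closed geodesic of $S$ which is not a boundary. The $\eps$-\emph{thick part} is the compact set $\M^{\ge\eps}_{g,n}(\mathbf L)=\{\sys\ge\eps\}$. We ask which fraction of the volume it carries.

For closed surfaces, Mirzakhani showed that the complement has probability of order $\eps^2$ for small $\eps$ \cite{Mir3}, and Mirzakhani and Petri computed the large genus limit \cite{MP}. With many cusps the systole is small. Hide and Thomas proved a Poisson limit for the geodesics of length of order $n^{-1/2}$ on punctured spheres \cite{HT1}, and obtained large $n$ volume asymptotics in fixed genus \cite{HT2}. Wang et al.\ recently found asymptotics of $V_{g,n}$ which are uniform in $n$, and the limiting processes of short curves when $g$ and $n$ grow together \cite{Wetal}.

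These results describe the typical systole. When $\eps$ is fixed and $n\gg\sqrt g$, the thick part is a rare event, and its size is not given by a limit law. The tail bound of \cite[Proposition 1.3]{HT1} is polynomial, and the need for better ones is pointed out there. To our knowledge the order of $\log\PP_{g,n}(\sys\ge\eps)$ was not known, even in genus $0$. Inclusion--exclusion gives an exact formula, but its terms are exponentially large while their sum is exponentially small.

We solve this problem below the collar constant $\eps_*=2\,\mathrm{arcsinh}\,1$. Put
\begin{equation}\label{Lambda}
\Lambda_{g,n}(\mathbf L)=\frac{1}{4V_{g,n}(\mathbf L)}\Big(V_{g-1,n+2}(\mathbf L,0,0)+\sum_{\substack{g_1+g_2=g\\ I\sqcup J=\{1,\ldots,n\}}}V_{g_1,|I|+1}(\mathbf L_I,0)\,V_{g_2,|J|+1}(\mathbf L_J,0)\Big),
\end{equation}
where the sum is over ordered splittings and unstable terms are zero. For a given moduli space, $\PP_{g,n,\mathbf L}(\sys<\eps)\sim\Lambda_{g,n}(\mathbf L)\,\eps^2$ as $\eps\to0$.

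\begin{theorem}\label{T1}
Let $2g-2+n>0$, $(g,n)\ne(0,3)$, and $\mathbf L\in[0,\infty)^n$.
\begin{itemize}
\item[(i)] $\log\PP_{g,n,\mathbf L}(\sys\ge\eps)$ is a concave function of $\eps^2\in[0,\eps_*^2]$, and on this interval
$$\PP_{g,n,\mathbf L}(\sys\ge\eps)\le\exp\big(-\Lambda_{g,n}(\mathbf L)\,\eps^2\big).$$
\item[(ii)] For every $\eps_1<\eps_*$ there is a constant $C$, independent of $g$, $n$ and $\mathbf L$, such that for $\eps\le\eps_1$
$$\PP_{g,n,\mathbf L}(\sys\ge\eps)\ge\exp\big(-(1+C\eps)\,\Lambda_{g,n}(\mathbf L)\,\eps^2\big).$$
\item[(iii)] For cusps, $\Lambda_{g,n}\asymp 1+n^2/(g+n)$, with absolute constants.
\end{itemize}
\end{theorem}

Thus, for fixed $\eps<\eps_*$, the thick part carries a fraction bounded away from $0$ when $n=O(\sqrt g)$, a fraction $e^{-\Theta(n^2/g)}$ when $\sqrt g\le n\le g$, and a fraction $e^{-\Theta(n)}$ when $n\ge g$. Moreover $\log\PP_{g,n}(\sys\ge\eps)\sim-\Lambda_{g,n}\eps^2$ as $\eps\to0$, however $g$ and $n$ vary. This contains the convergence of $\Lambda_{g,n}\sys^2$ to an exponential variable when $\Lambda_{g,n}\to\infty$, and extends it to all moderate deviations.

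When cusps dominate, the rate is explicit. Let $J_\nu$ be the Bessel functions and $j_{\nu,k}$ their positive zeroes. For $0\le\rho\le1/13$, the function
\begin{equation}\label{Xrho}
X_\rho(y)=\frac{\sqrt y\,J_1(2\sqrt y)}{J_0(2\sqrt{\rho y})}
\end{equation}
has a unique critical point $y_\rho$ in $(0,j_{1,1}^2/4)$, see Lemma~\ref{Ldisc}. We set
\begin{equation}\label{Arho}
x_\rho=X_\rho(y_\rho),\qquad A_\rho=\frac{\sqrt{-X_\rho''(y_\rho)}}{x_\rho^{5/2}\,J_0(2\sqrt{\rho y_\rho})^2}.
\end{equation}

\begin{theorem}\label{T2}
Let $0<\eps\le\eps_*$, $s=\eps^2/4\pi^2$, $\rho=s/(1+s)$, and
$$I(\eps)=\log\frac{x_\rho}{(1+s)\,x_0}.$$
\begin{itemize}
\item[(i)] For fixed $g\ge0$ and $n\to\infty$,
$$\PP_{g,n}(\sys\ge\eps)=\Big(\frac{(1+s)^3A_\rho}{A_0}\Big)^{g-1}e^{-nI(\eps)}\big(1+O(n^{-1/2})\big).$$
\item[(ii)] If $n\to\infty$ and $g=o(n)$, then $\frac1n\log\PP_{g,n}(\sys\ge\eps)\to-I(\eps)$.
\end{itemize}
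\end{theorem}

\subsection{Motivations}

Many estimates on hyperbolic surfaces require a lower bound on the systole. Thick parts were used in this way by Lipnowski and Wright to study the spectral gap in large genus \cite{LW}. Theorem~\ref{T1} gives the cost of this conditioning for any number of cusps.

The sets $\M^{\ge\eps}_{g,n}(\eps,\ldots,\eps)$ with $\eps\le\eps_*$ are the hyperbolic string vertices of Costello and Zwiebach \cite{CZ}. Their volumes, and more generally those of the thick parts, satisfy a twisted form of Mirzakhani's recursion. This was shown by F\i rat and Valdes-Meller \cite{FV}, using the twisting procedure of Andersen, Borot and Orantin \cite{ABO}. Theorem~\ref{T3} below gives the large $n$ asymptotics of the volumes of these vertices.

Our starting point, Proposition~\ref{Pformula}, is a formula of Duistermaat--Heckman type. It follows quickly from Mirzakhani's work \cite{Mir1,Mir2}, it repackages the graph sums of \cite{ABO}, and we make no claim of priority for it. Log-concavity of Duistermaat--Heckman densities in the K\"ahler case is due to Graham \cite{Gra}. Positivity of divisors was used to estimate $V_{g,n}$ by Schumacher and Trapani \cite{ST}. What we add is that the relevant class stays ample up to $\eps_*$, so that the Hodge index theorem becomes a correlation inequality for short geodesics, and that this inequality can be reversed up to a uniform error.

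\subsection{Outline}

We first express the volume of the thick part as an intersection number (Section~\ref{S2}). We then establish the positivity of the class involved, and deduce log-concavity and a uniform bound on the dependence on the boundary lengths (Section~\ref{S3}). The proof of Theorem~\ref{T1} is completed in Section~\ref{S4}. Theorem~\ref{T2} is proved in Section~\ref{S5}, where the generating series of all genera are expressed through one function of genus $0$, following \cite{IZ,MaZ}.

\section{The volume of the thick part}\label{S2}

\subsection{Definitions and notations}

We write $\chi=2g-2+n>0$ and $d=3g-3+n$, so that $d\le3\chi/2$ and $\chi\asymp g+n$. Volumes and intersection numbers are taken in the orbifold sense, for instance $V_{1,1}(L)=(L^2+4\pi^2)/48$. Lengths are replaced by the \emph{parameters}
$$s=\frac{\eps^2}{4\pi^2},\qquad b_i=\frac{L_i^2}{4\pi^2},\qquad u_\gamma=\frac{\ell(\gamma)^2}{4\pi^2}.$$
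We will use the numerical fact
\begin{equation}\label{beta}
s_*=\frac{\eps_*^2}{4\pi^2}=0.0787\ldots<\frac1{12},\qquad\text{and we put }\beta=1-12s_*>0.
\end{equation}

On $\Mb_{g,n}$ we have the cotangent classes $\psi_i$ and their sum $\psi$, the Arbarello--Cornalba classes $\kappa_k$ with $\kappa=\kappa_1$ and $\kappa_0=\chi$, the Hodge class $\lambda$, and the total boundary class $\delta$. The following facts are standard \cite{ACG}. The class $\kappa$ is ample, the classes $\psi_i$ and $\lambda$ are nef, and
\begin{equation}\label{mumford}
\kappa=12\lambda-\delta+\psi.
\end{equation}
Let $\mathcal G_k$ be the set of stable graphs of type $(g,n)$ with $k$ edges, and $\xi_\Gamma$ the gluing map of $\Gamma$. Then $\delta=\sum_{\Gamma\in\mathcal G_1}|\Aut\Gamma|^{-1}\xi_{\Gamma*}1$. For $\Gamma\in\mathcal G_1$, with classes $\psi',\psi''$ at the two branches of the node,
\begin{equation}\label{glue}
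\xi_\Gamma^*\kappa=\kappa,\qquad\xi_\Gamma^*\delta=\delta-\psi'-\psi'',
\end{equation}
where the classes on the right are summed over the vertices. Finally let $\pi:\Mb_{g,n+1}\to\Mb_{g,n}$ forget a point $\bullet$, and let $D_j$ be the divisor where $\bullet$ meets the $j$-th point. Then
\begin{equation}\label{forget}
\begin{gathered}
\kappa=\pi^*\kappa+\psi_\bullet,\qquad\psi_j=\pi^*\psi_j+D_j,\qquad\delta=\pi^*\delta+\sum_jD_j,\\
\psi_\bullet D_j=0,\qquad\pi_*\psi_\bullet^{k+1}=\kappa_k.
\end{gathered}
\end{equation}

\subsection{Cutting along short geodesics}

In this section, a geodesic is a simple closed geodesic which is not a boundary. By the collar lemma \cite[Chapter 4]{Bus}, two distinct geodesics with parameters at most $s_*$ are disjoint.

Let $\mu$ be the Weil--Petersson measure divided by $(2\pi^2)^d$, and put $w_{g,n}(s;\mathbf b)=\mu(\M^{\ge\eps}_{g,n}(\mathbf L))$. For a stable graph $\Gamma$ with parameters $\mathbf u=(u_e)$ on its edges, $w_\Gamma(s;\mathbf b,\mathbf u)$ denotes the product of the $w$'s over the vertices. Both halves of the edge $e$ carry the parameter $u_e$.

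A multicurve $\mathfrak c$ is a possibly empty set of disjoint geodesics, and its topological type is a stable graph. Let $F(S,\mathfrak c)\ge0$ depend only on the parameters of $\mathfrak c$ and on the cut surface $S\setminus\mathfrak c$. Since $\ell\,\dd\ell=2\pi^2\dd u$, Mirzakhani's integration formula \cite{Mir1} reads
\begin{equation}\label{MIF}
\int\sum_{\mathfrak c}F(S,\mathfrak c)\,\dd\mu(S)=\sum_\Gamma\frac1{|\Aut\Gamma|}\int\prod_e\dd u_e\int F\prod_{\text{vertices}}\dd\mu.
\end{equation}

\begin{lemma}\label{Lcut}
Let $s\le s_*$, and let $\varphi\ge0$ be bounded, measurable and supported in $[0,s_*]$. Then
$$\int\sum_{\mathfrak c}\mathbf 1\{u_{\gamma}\ge s\text{ for all }\gamma\notin\mathfrak c\}\prod_{\gamma\in\mathfrak c}\varphi(u_\gamma)\,\dd\mu=\sum_\Gamma\frac1{|\Aut\Gamma|}\int w_\Gamma(s;\mathbf b,\mathbf u)\prod_e\varphi(u_e)\,\dd u_e.$$
\end{lemma}

\proof When the product is non-zero, a geodesic $\gamma\notin\mathfrak c$ with $u_\gamma<s$ is disjoint from $\mathfrak c$. So the indicator says exactly that each component of $S\setminus\mathfrak c$ is thick, and \eqref{MIF} applies. \qed

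\subsection{Representation by intersection numbers}

For real $s$ and $\mathbf b$ we define
\begin{equation}\label{defv}
H_{g,n}(s;\mathbf b)=\kappa+\sum_{i=1}^nb_i\psi_i-s\delta,\qquad v_{g,n}(s;\mathbf b)=\int_{\Mb_{g,n}}e^{H_{g,n}(s;\mathbf b)},
\end{equation}
and we define $v_\Gamma$ as a product over vertices, as above.

\begin{proposition}\label{Pformula}
For $0\le s\le s_*$ and $\mathbf b\in[0,\infty)^n$, we have $w_{g,n}(s;\mathbf b)=v_{g,n}(s;\mathbf b)$. Equivalently,
$$\boxed{\mathrm{Vol}\big(\M^{\ge\eps}_{g,n}(\mathbf L)\big)=\int_{\Mb_{g,n}}\exp\Big(2\pi^2\kappa+\frac12\sum_{i}L_i^2\psi_i-\frac{\eps^2}2\,\delta\Big).}$$
\end{proposition}

\proof The case $s=0$ is the theorem of Wolpert and Mirzakhani \cite{Wol,Mir2}. By \eqref{glue},
\begin{equation}\label{ode}
-\partial_sv_{g,n}(s;\mathbf b)=\sum_{\Gamma\in\mathcal G_1}\frac{v_\Gamma(s;\mathbf b,s)}{|\Aut\Gamma|}.
\end{equation}
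Almost every surface outside the thick part has a unique shortest geodesic, because the lengths of two disjoint geodesics are part of a system of Fenchel--Nielsen coordinates. Apply \eqref{MIF} to the indicator that $\mathfrak c=\{\gamma\}$, that $u_\gamma<s$, and that no geodesic is shorter than $\gamma$. By the collar lemma, the last condition only involves $S\setminus\gamma$. We get
$$w_{g,n}(0;\mathbf b)-w_{g,n}(s;\mathbf b)=\sum_{\Gamma\in\mathcal G_1}\frac1{|\Aut\Gamma|}\int_0^sw_\Gamma(u;\mathbf b,u)\,\dd u.$$
This is the integrated form of \eqref{ode}, and the result follows by induction on $d$. \qed

\section{Positivity and consequences}\label{S3}

\subsection{A nef class}

The next lemma is a variant of the Cornalba--Harris inequality.

\begin{lemma}\label{Lnef}
The class $N_{g,n}=\kappa-\delta/12$ is nef on $\Mb_{g,n}$.
\end{lemma}

\proof We use induction on $d$. Let $B$ be a complete irreducible curve in $\Mb_{g,n}$. If $B$ lies in the boundary, a finite cover of $B$ lifts along some $\xi_\Gamma$ with $\Gamma\in\mathcal G_1$. By \eqref{glue}, $\xi_\Gamma^*N_{g,n}$ is the sum of the classes $N$ of the vertices and of $(\psi'+\psi'')/12$, which is nef by induction.

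Otherwise, all boundary divisors have non-negative degree on $B$. There are four cases.
\begin{itemize}
\item If $g=0$, then $N_{0,n}=\psi-\frac{13}{12}\delta$. The class $\psi$ is a sum of boundary divisors, in which a divisor separating $j$ points from $n-j$ has coefficient $j(n-j)/(n-1)\ge4/3$. So $N_{0,n}\cdot B\ge0$.
\item If $(g,n)=(1,1)$, then $N_{1,1}$ has degree $\frac1{24}-\frac1{12}\cdot\frac12=0$.
\item If $n=0$, then $N_{g,0}=\frac{13}{12}(11\lambda-\delta)+\frac1{12}\lambda$, and $11\lambda-\delta$ is nef \cite{CH}.
\item In the other cases $g\ge1$, and we can forget a point $\bullet$. By \eqref{forget}, $N_{g,n}=\pi^*N_{g,n-1}+\psi_\bullet-\frac1{12}\sum_jD_j$. The class $\psi_\bullet$ is the pullback of the nef class $\psi_\bullet$ from $\Mb_{g,1}$, plus the sum of all boundary divisors where $\bullet$ lies on a rational tail. These include the $D_j$. So $N_{g,n}\cdot B\ge0$. \qed
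\end{itemize}

From now on $0\le s\le s_*$ and $\mathbf b\in[0,\infty)^n$, unless stated otherwise. We have
\begin{equation}\label{decomp}
H_{g,n}(s;\mathbf b)=(1-12s)\kappa+12sN_{g,n}+\sum_ib_i\psi_i.
\end{equation}
Hence $H_{g,n}(s;\mathbf b)-\beta\kappa$ is nef, and $H_{g,n}(s;\mathbf b)$ is ample. In particular $v_{g,n}(s;\mathbf b)$ is positive and non-decreasing in each $b_i$.

\subsection{Log-concavity}

We use the Khovanskii--Teissier inequalities \cite[\S1.6]{Laz} on the coarse moduli space. For nef classes $P,Q$ on an irreducible projective variety of dimension $m$, they state that the sequence $c_j=P^jQ^{m-j}$ is log-concave. We need two consequences. First,
\begin{equation}\label{KT}
c_1c_{j+1}\le c_2c_j\qquad(1\le j<m),
\end{equation}
which is clear for ample classes and passes to the limit. Second, $P\mapsto(P^m)^{1/m}$ is concave on the nef cone.

Suppose $d>0$, fix $\mathbf b$, and put
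\begin{equation}\label{defr}
r(s)=-\partial_s\log v_{g,n}(s;\mathbf b)=\frac1{v_{g,n}(s;\mathbf b)}\sum_{\Gamma\in\mathcal G_1}\frac{v_\Gamma(s;\mathbf b,s)}{|\Aut\Gamma|}>0.
\end{equation}
Comparison with \eqref{Lambda} gives $r(0)=4\pi^2\Lambda_{g,n}(\mathbf L)$. By Proposition~\ref{Pformula},
\begin{equation}\label{Pr}
\PP_{g,n,\mathbf L}(\sys\ge\eps)=\exp\Big(-\int_0^sr(u)\,\dd u\Big).
\end{equation}

\noindent\textbf{Proof of Theorem~\ref{T1}(i).} The class $H_{g,n}(s;\mathbf b)$ is ample and affine in $s$. So $\log v_{g,n}(s;\mathbf b)$ is concave in $s$, that is, $r$ is non-decreasing. Then \eqref{Pr} is at most $e^{-r(0)s}$. \qed

\subsection{Dependence on the boundary lengths}

At $s=0$, the two lemmas below are versions of estimates of Mirzakhani \cite[\S3]{Mir3}. We need them for thick parts, and we derive them from \eqref{KT}. The use of the forgetful map is as in the work of Do and Norbury \cite{DN}. Put $M_0=3/(2\beta)$, and for $x\ge0$ define
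$$\Theta(x)=\partial_{b_\bullet}v_{g,n+1}(s;\mathbf b,b_\bullet)\big|_{b_\bullet=x-1}.$$

\begin{lemma}\label{Ltheta}
We have $\Theta(0)=\chi\,v_{g,n}(s;\mathbf b)$, and $0\le\Theta'(x)\le M_0\Theta(x)$ for $x\ge0$.
\end{lemma}

\proof Write $H=H_{g,n}(s;\mathbf b)$. By \eqref{forget},
$$H_{g,n+1}(s;\mathbf b,x-1)=\pi^*H+x\psi_\bullet+\sum_j(b_j-s)D_j.$$
Since $\psi_\bullet D_j=0$, we obtain
$$\Theta(x)=\int\psi_\bullet\,e^{\pi^*H+x\psi_\bullet}=\sum_{k=0}^d\frac{x^k}{k!}K_k,\qquad K_k=\frac{a_k}{(d-k)!},\qquad a_k=\psi_\bullet^{k+1}(\pi^*H)^{d-k}\ge0.$$
Here $a_0=\chi H^d$, which gives $\Theta(0)$. If $d=0$ we are done. Otherwise $a_1=\kappa H^{d-1}\le H^d/\beta$, because $H-\beta\kappa$ is nef. The inequality \eqref{KT} for $\psi_\bullet$ and $\pi^*H$ gives $a_{k+1}\le a_k/(\beta\chi)$. Therefore $K_{k+1}\le dK_k/(\beta\chi)\le M_0K_k$. \qed

\begin{lemma}\label{Llip}
Let $M=e^{3/2}/\beta$. For all stable $(g,n)$, all $s\in[0,s_*]$ and all $\mathbf b\in[0,\infty)^n$,
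$$0\le\partial_{b_i}\log v_{g,n}(s;\mathbf b)\le M.$$
\end{lemma}

\proof We have $v_{0,3}=1$ and $v_{1,1}=(1+b_1-12s)/24$, for which the claim holds. In all other cases we can forget the $i$-th point. So consider $v_{g,n+1}(s;\mathbf b,b_\bullet)$ with $(g,n)$ stable and $b_\bullet\ge0$. The class
$$H_{g,n+1}(s;\mathbf b,b_\bullet-\beta)=\big(H_{g,n+1}(s;\mathbf b,b_\bullet)-\beta\kappa\big)+\beta\,\pi^*\kappa$$
is nef, so $v_{g,n+1}(s;\mathbf b,b_\bullet-\beta)\ge0$. With $x=1+b_\bullet$, Lemma~\ref{Ltheta} gives
$$v_{g,n+1}(s;\mathbf b,b_\bullet)\ge\int_{x-\beta}^x\Theta(x')\,\dd x'\ge\beta e^{-M_0\beta}\,\Theta(x)=\Theta(x)/M.$$
\qed

\section{The uniform law of the systole}\label{S4}

\subsection{A bound on the concavity}

We now show that $r$ cannot increase quickly. We compare two ways of inserting short geodesics in a thick surface: just below the threshold, and just above it. The first one computes the volume at a lower threshold. The second one computes an exponential moment, to which Jensen's inequality applies.

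\begin{proposition}\label{Prev}
Let $C_1=4M+1$. If $0<s<s_*$ and $0<a\le\min\big(s,(s_*-s)^2\big)$, then
$$r(s-a/2)\ge(1-2C_1\sqrt a)\,r(s).$$
\end{proposition}

\proof We drop $g$, $n$ and $\mathbf b$ from the notation. Introduce the polynomial
$$\Phi(z)=\frac1{v(s)}\sum_{k\ge0}z^k\sum_{\Gamma\in\mathcal G_k}\frac{v_\Gamma(s;s,\ldots,s)}{|\Aut\Gamma|}.$$
By Lemma~\ref{Llip}, changing the parameter of one edge by $h$ changes $\log v_\Gamma$ by at most $2M|h|$.

First apply Lemma~\ref{Lcut} with $\varphi=\mathbf 1_{[s-a,s)}$. The integrand on the left is the indicator that all geodesics have parameter at least $s-a$. Indeed, on such a surface the only multicurve which contributes is the set of all geodesics with parameter less than $s$, and on other surfaces there is none. Hence
\begin{equation}\label{below}
\frac{v(s-a)}{v(s)}\ge\Phi\big(ae^{-2Ma}\big).
\end{equation}

Next let $h=\sqrt a$, so that $s+h\le s_*$. Let $\mathcal N$ be the number of geodesics with parameter in $[s,s+h)$, and let $\mathbb E$ be the expectation conditioned on the thick part at level $s$. The geodesics counted by $\mathcal N$ are disjoint, so every subset of them is a multicurve. For $\eta>0$, Lemma~\ref{Lcut} with $\varphi=\eta\mathbf 1_{[s,s+h)}$ gives
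\begin{equation}\label{above}
\mathbb E\big[(1+\eta)^{\mathcal N}\big]=\frac1{v(s)}\sum_\Gamma\frac{\eta^{|E(\Gamma)|}}{|\Aut\Gamma|}\int_{[s,s+h)^{E(\Gamma)}}v_\Gamma(s;\mathbf u)\,\dd\mathbf u\le\Phi\big(\eta he^{2Mh}\big).
\end{equation}
The coefficient of $\eta$ in this identity is $\mathbb E[\mathcal N]$. Since $v_\Gamma$ is non-decreasing in $\mathbf u$, it is at least $h\,r(s)$.

Choose $\eta=\sqrt a\,e^{-2M(a+\sqrt a)}$, so that the arguments of $\Phi$ in \eqref{below} and \eqref{above} coincide. Jensen's inequality yields
$$\int_{s-a}^sr(u)\,\dd u=\log\frac{v(s-a)}{v(s)}\ge\log\mathbb E\big[(1+\eta)^{\mathcal N}\big]\ge\sqrt a\,\log(1+\eta)\,r(s).$$
We have $\sqrt a\,(1-4M\sqrt a)\le\eta\le\sqrt a$ and $\log(1+\eta)\ge\eta-\eta^2/2$. So the right-hand side is at least $a(1-C_1\sqrt a)\,r(s)$. As $r$ is non-decreasing, the left-hand side is at most $\frac a2r(s-a/2)+\frac a2r(s)$. The result follows. \qed

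\noindent\textbf{Proof of Theorem~\ref{T1}(ii).} Let $s_1=\eps_1^2/4\pi^2$ and $a_0=\min\big((s_*-s_1)^2,(4C_1)^{-2}\big)$. Let $0<s\le s_1$.

If $s\le a_0$, we apply Proposition~\ref{Prev} at the points $2^{-j}s$, with $a=2^{-j}s$. Using $1-z\ge e^{-2z}$ for $0\le z\le1/2$, we get
$$r(0)\ge r(s)\prod_{j\ge0}\big(1-2C_1\sqrt{2^{-j}s}\big)\ge e^{-14C_1\sqrt s}\,r(s).$$
If $s>a_0$, the choice $a=a_0$ gives $r(s)\le2r(s-a_0/2)$, and at most $2s_1/a_0$ such steps lead to the first case.

Altogether $r(s)\le(1+C'\sqrt s)\,r(0)$ on $[0,s_1]$, where $C'$ depends only on $s_1$. We conclude by \eqref{Pr}. \qed

\subsection{Order of magnitude of the intensity}

In this paragraph $v_{g,n}$ stands for $v_{g,n}(0;\mathbf 0)$, and all constants are absolute. Since $H_{g,n+1}(0;\mathbf 0,-1)=\pi^*\kappa$ has vanishing top power, we have $v_{g,n+1}=\int_0^1\Theta(x)\,\dd x$. Lemma~\ref{Ltheta} then gives
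\begin{equation}\label{addcusp}
\chi\,v_{g,n}\le v_{g,n+1}\le e^{M_0}\chi\,v_{g,n}.
\end{equation}
It is known that $\log v_{g,1}=\log(2g)!+O(g)$, see \cite[Theorem 1.2]{MZ}. With \eqref{addcusp}, this implies for all stable $(g,n)$
\begin{equation}\label{factorial}
\log v_{g,n}=\log\chi!+O(\chi).
\end{equation}
We also use the first KdV equation \cite{Kon}, in the form which applies to Weil--Petersson volumes \cite[\S2]{MZ}:
\begin{equation}\label{kdv}
\int_{\Mb_{g,n+2}}\psi_1e^\kappa=\frac1{12}\,v_{g-1,n+4}+\frac12\sum_{\substack{g_1+g_2=g\\ I\sqcup J=\{1,\ldots,n\}}}v_{g_1,|I|+2}\,v_{g_2,|J|+2}.
\end{equation}

\noindent\textbf{Proof of Theorem~\ref{T1}(iii).} For a splitting, put $\chi_1=2g_1-1+|I|$ and $\chi_2=\chi-\chi_1$. It is stable when $\chi_1,\chi_2\ge1$. Then $2r(0)=B_0+\sum B_{g_1,I}$, where the sum is over stable splittings and
$$B_0=\frac{v_{g-1,n+2}}{v_{g,n}},\qquad B_{g_1,I}=\frac{v_{g_1,|I|+1}\,v_{g_2,|J|+1}}{v_{g,n}}.$$
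By Lemma~\ref{Ltheta} and \eqref{addcusp}, the left-hand side of \eqref{kdv} is of order $\chi^2v_{g,n}$. On the right-hand side, the splittings with $\chi_1=0$ or $\chi_2=0$ contribute $nv_{g,n+1}$. We apply \eqref{addcusp} to all terms and divide by $\chi^2v_{g,n}$:
\begin{equation}\label{sumrule}
B_0+\sum\frac{\chi_1\chi_2}{\chi^2}\,B_{g_1,I}+\frac n\chi\asymp1.
\end{equation}

\emph{Lower bound.} By \eqref{sumrule}, $2r(0)+n/\chi\ge c$ for some $c>0$. If $n\ge2$, the splittings with $g_1=0$ and $|I|=2$ give $2r(0)\ge\binom n2v_{g,n-1}/v_{g,n}\ge c'n^2/\chi$. If $n/\chi\le c/2$, these two inequalities give the claim. If $n/\chi>c/2$ and $n\ge2$, then $n^2/\chi>c$ and the second one suffices. Only finitely many $(g,n)$ remain, and $r(0)>0$ for each of them.

\emph{Upper bound.} By \eqref{sumrule}, $B_0=O(1)$ and $\sum B_{g_1,I}=O(\chi)$. Let $\theta\in(0,1/2]$ be an absolute constant, to be chosen below. If $n\ge\theta\chi$ we are done, so assume $n<\theta\chi$. By \eqref{sumrule} again, the splittings with $\chi_1,\chi_2>\theta\chi$ contribute $O(\theta^{-2})$. By symmetry it remains to treat those with $m=\chi_1\le\theta\chi$.

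Let $k=|I|$, so that $k\le m+1$. Adding $m$ cusps with \eqref{addcusp}, and then using $g_1$ times the bound $B_0=O(1)$, we find
$$(\chi/2)^m\,v_{g_2,n-k+1}\le v_{g-g_1,n+2g_1}\le C^{g_1}v_{g,n}.$$
With \eqref{factorial} for $v_{g_1,k+1}$, this gives $B_{g_1,I}\le m!\,(C_2/\chi)^m$, where $C_2\ge1$ does not depend on $\theta$. We have $m!\binom nk\le(n+m)^{m+1}$ for $k\le m+1$. Choose $\theta=1/(4C_2)$, so that $C_2(n+m)/\chi\le1/2$. The remaining contribution is then at most
$$\sum_{1\le m\le\theta\chi}(m+2)(n+m)^{m+1}\Big(\frac{C_2}\chi\Big)^m\le\frac{C_2}\chi\sum_{m\ge1}(m+2)(n+m)^2\,2^{1-m}=O\Big(\frac{1+n^2}\chi\Big).$$
\qed

\section{Surfaces with many boundaries}\label{S5}

\subsection{Generating series and substitution}

We take all $b_i$ equal to $b$, with $0\le b\le s\le s_*$. Eliminating $\delta$ with \eqref{mumford}, we obtain
\begin{equation}\label{defq}
v_{g,n}(s;b,\ldots,b)=(1+s)^{d}\,q_{g,n},\qquad q_{g,n}=\int_{\Mb_{g,n}}e^{\kappa-\rho\psi-\sigma\lambda},
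\end{equation}
where
$$\rho=\frac{s-b}{1+s}\in\Big[0,\frac1{13}\Big],\qquad\sigma=\frac{12s}{1+s}\in[0,1).$$
Let $F_g(x)=\sum_nq_{g,n}x^n/n!$. By \cite{KMZ,MaZ}, the factor $e^\kappa$ can be traded for extra marked points, each weighted by $\psi_j(1-e^{-\psi_j})$. Since $\lambda$ is preserved by forgetful maps, this gives
$$F_g(x)=\sum_n\frac1{n!}\int_{\Mb_{g,n}}e^{-\sigma\lambda}\prod_{i=1}^nt(\psi_i),\qquad t(z)=\sum_{k\ge0}t_kz^k=xe^{-\rho z}+z(1-e^{-z}).$$
We introduce the variables of Itzykson and Zuber \cite{IZ}:
$$T_k(y)=\sum_{j\ge0}t_{k+j}\frac{y^j}{j!}=\partial_y^kT_0(y),\qquad T_0(y)=xE(y)+y-\sqrt y\,J_1(2\sqrt y),$$
where $E(y)=J_0(2\sqrt{\rho y})$. We evaluate them at the series $y=y(x)=x+O(x^2)$ which solves $T_0(y)=y$. In the notation \eqref{Xrho}, this means
\begin{equation}\label{subst}
X_\rho(y)=x,\qquad\text{and then}\qquad1-T_1=E\,X_\rho',\qquad T_2=-E\,X_\rho''-2E'X_\rho'.
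\end{equation}

For $g\ge2$, the string equation says that $F_g$ is invariant under the flow $t_k\mapsto T_k(y)-\delta_{k,0}\,y$. Our choice of $y$ removes $t_0$, and the dilaton equation then removes $t_1$. The result is
\begin{equation}\label{Fg}
F_g(x)=\sum_{m=0}^{3g-3}\frac1{m!\,(1-T_1)^{2g-2+m}}\int_{\Mb_{g,m}}e^{-\sigma\lambda}\prod_{i=1}^m\Big(\sum_{k\ge2}T_k\psi_i^k\Big).
\end{equation}
The bound on $m$ comes from the dimension, and only $\psi_1^2\cdots\psi_m^2$ contributes to the term $m=3g-3$. In genus $0$ and $1$, the corresponding formulas of \cite{IZ} give
\begin{equation}\label{F01}
F_0'''(x)=\frac{E(y)^3}{1-T_1},\qquad F_1(x)=-\frac{\log(1-T_1)}{24}-\frac{\sigma y}{24}.
\end{equation}
The last term is the contribution of $\lambda$. It comes from the term $\int_{\Mb_{1,1}}\lambda=1/24$ in the string equation, since the integrals of $\lambda$ vanish for dimensional reasons once $t_0=0$.

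\subsection{Analytic properties}

A $\Delta$-domain at $x_\rho$ is a disc of radius larger than $x_\rho$ centered at $0$, with a closed sector of half-angle less than $\pi/2$ around $[x_\rho,\infty)$ removed.

\begin{lemma}\label{Ldisc}
For $0\le\rho\le1/13$, the function $X_\rho$ has a unique critical point $y_\rho$ in $(0,j_{1,1}^2/4)$, and $B=-X_\rho''(y_\rho)>0$. The series $y(x)$ is analytic in a $\Delta$-domain at $x_\rho$, in which $1-T_1$ does not vanish. At $x_\rho$, both have convergent expansions in powers of $\sqrt{x_\rho-x}$, and
\begin{equation}\label{edge}
1-T_1\sim E(y_\rho)\sqrt{2B(x_\rho-x)},\qquad T_2\to E(y_\rho)\,B.
\end{equation}
\end{lemma}

\proof The equation \eqref{subst} reads $y=x\phi(y)$, and the product formulas for Bessel functions give
$$\phi(y)=\frac y{X_\rho(y)}=\prod_{k\ge1}\frac{1-4\rho y/j_{0,k}^2}{1-4y/j_{1,k}^2}.$$
The zeroes $j_{\nu,k}$ increase with $\nu$. So $j_{0,k}>j_{-1/2,k}=(k-\frac12)\pi$ and $j_{1,k}<j_{3/2,k}<(k+\frac12)\pi$. Hence $j_{0,k}^2/j_{1,k}^2>1/9>\rho$. Each factor, and therefore $\phi$, has positive Taylor coefficients, and $\phi$ has its first pole at $j_{1,1}^2/4$.

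It follows that $y\phi'-\phi$ increases from $-1$ to $+\infty$ on $(0,j_{1,1}^2/4)$. Its unique zero is $y_\rho$, and there $X_\rho''=-y\phi''/\phi^2<0$. By the singular inversion theorem \cite[Theorem VI.6]{FS}, $y(x)$ is analytic in a $\Delta$-domain and has a square root singularity with $y_\rho-y\sim\sqrt{2(x_\rho-x)/B}$.

For $|x|\le x_\rho$ we have $|y(x)|\le y_\rho$, which is smaller than the first zero of $E$. After shrinking the domain, $1-T_1=E(y)/y'(x)$ is thus analytic and non-zero in it. Finally \eqref{edge} follows from \eqref{subst}. \qed

\subsection{Fixed genus}

\begin{theorem}\label{T3}
Fix $g\ge0$ and $0\le L\le\eps\le\eps_*$. Let $s=\eps^2/4\pi^2$ and $\rho=(\eps^2-L^2)/(4\pi^2+\eps^2)$. As $n\to\infty$,
$$\boxed{\frac{\mathrm{Vol}\big(\M_{g,n}^{\ge\eps}(L,\ldots,L)\big)}{V_{g,n}}=(1+s)^{3g-3+n}\Big(\frac{A_\rho}{A_0}\Big)^{g-1}\Big(\frac{x_0}{x_\rho}\Big)^n\big(1+O(n^{-1/2})\big).}$$
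\end{theorem}

\proof By Lemma~\ref{Ldisc}, the functions in \eqref{Fg} and \eqref{F01} are analytic in a $\Delta$-domain. They have expansions in powers of $\sqrt\zeta$, where $\zeta=1-x/x_\rho$, apart from one logarithm in genus $1$.

For $g\ge2$ the most singular term of \eqref{Fg} is the one with $m=3g-3$. It does not involve $\sigma$. By \eqref{edge} and \eqref{Arho},
$$F_g(x)=\frac{\int_{\Mb_{g,3g-3}}\psi_1^2\cdots\psi_{3g-3}^2}{(3g-3)!}\,\frac{A_\rho^{g-1}}{(2\zeta)^{5(g-1)/2}}\big(1+O(\sqrt\zeta)\big).$$
The integral in the numerator is positive. Similarly,
$$F_1(x)=-\frac{\log\zeta}{48}+\mathrm{const}+O(\sqrt\zeta),\qquad F_0'''(x)=\frac{1+O(\sqrt\zeta)}{x_\rho^3\,A_\rho\sqrt{2\zeta}}.$$
In all cases, singularity analysis \cite[Chapter VI]{FS} gives
\begin{equation}\label{qasym}
q_{g,n}=c_g\,A_\rho^{g-1}\,n!\;n^{(5g-7)/2}\,x_\rho^{-n}\big(1+O(n^{-1/2})\big),
\end{equation}
where $c_g>0$ depends only on $g$. We divide by the same formula at $s=b=0$, which is that of Manin and Zograf \cite{MaZ}, and use \eqref{defq} and Proposition~\ref{Pformula}. \qed

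The case $L=0$ is Theorem~\ref{T2}(i). The case $L=\eps$ has $\rho=0$, and gives the following.

\begin{corollary}
For fixed $g$ and $\eps\le\eps_*$, the hyperbolic string vertex $\M_{g,n}^{\ge\eps}(\eps,\ldots,\eps)$ has volume
$$\Big(1+\frac{\eps^2}{4\pi^2}\Big)^{3g-3+n}\,V_{g,n}\,\big(1+O(n^{-1/2})\big).$$
In genus $0$ there is no error term, because $\lambda=0$ in \eqref{defq}.
\end{corollary}

\subsection{Sublinear genus}

\noindent\textbf{Proof of Theorem~\ref{T2}(ii).} By part (i) we may assume $g\ge2$. We take $b=0$ and show that, for each $s\in[0,s_*]$ and $g=o(n)$,
\begin{equation}\label{goal}
\log q_{g,n}=\log\big(n!\,(2g)!\big)-n\log x_\rho+o(n).
\end{equation}
The theorem follows by subtracting the case $s=0$ and using \eqref{defq}.

\emph{Upper bound.} Fix $0<x<x_\rho$. The constants may depend on $x$, but not on $g$ or $n$. For $k\ge2$ we have $|t_k|\le(x+k)/k!$, so $|T_k|\le C\,2^k/k!$. Since $1-T_1>0$, there is $R\ge1$ with $|T_k|/(1-T_1)\le R^k/k!$ for all $k\ge2$. The classes $\lambda$ and $\psi_i$ are nef, so \eqref{Fg} gives
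$$F_g(x)\le C^g\sum_{m=0}^{3g-3}\frac1{m!}\int_{\Mb_{g,m}}e^{R(12\lambda+\psi)}.$$
By \eqref{mumford}, $13\kappa-(12\lambda+\psi)=12N_{g,m}$, which is nef. So the integral is at most $(13R)^{3g-3+m}\,v_{g,m}(0;\mathbf 0)$. By \eqref{factorial}, and since $(2g+m)!\le2^{2g+m}(2g)!\,m!$, we obtain $F_g(x)\le C^g(2g)!$ with a new constant. All $q_{g,n}$ are positive, hence $q_{g,n}\le C^g(2g)!\,n!\,x^{-n}$. We let $n\to\infty$ and then $x\to x_\rho$.

\emph{Lower bound.} Let $H=H_{g,n}(s;\mathbf 0)$. By Lemma~\ref{Lnef} and \eqref{decomp}, we have $\delta H^{d-1}\le12\,\kappa H^{d-1}\le12H^d/\beta$. Thus $r(s)\le12d/\beta$. In \eqref{defr}, keep only the graph in which all cusps lie on a vertex of genus $0$:
$$v_{g,n}(s;\mathbf 0)\ge\frac\beta{12d}\,v_{g,1}(s;s)\,v_{0,n+1}(s;\mathbf 0,s)\ge\frac{\beta^{3g-1}}{12d}\,v_{g,1}(0;0)\,v_{0,n+1}(s;\mathbf 0).$$
The second inequality uses the nefness of $H_{g,1}(s;s)-\beta\kappa$ and the monotonicity in the boundary parameters. We apply \eqref{factorial} to the first volume and \eqref{qasym} to the second. This proves the lower bound in \eqref{goal}, with an error $O(g+\log n)$. \qed

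\subsection{Examples and remaining cases}

For the smallest moduli spaces, Proposition~\ref{Pformula} gives, with $s=\eps^2/4\pi^2\le s_*$,
$$\PP_{0,4}(\sys\ge\eps)=1-3s,\qquad\PP_{1,1}(\sys\ge\eps)=1-12s,\qquad\PP_{0,5}(\sys\ge\eps)=(1-2s)^2.$$
The second example shows that the constant $1/12$ in Lemma~\ref{Lnef} is optimal.

For closed surfaces of large genus, the limit found in \cite{MP} is
$$\exp\Big(-\int_0^\eps\frac{\cosh\ell-1}{\ell}\,\dd\ell\Big)=\exp\Big(-\frac{\eps^2}4-\frac{\eps^4}{96}-\cdots\Big).$$
This agrees with Theorem~\ref{T1}, with $\Lambda_{g,0}\to1/4$. At the other extreme, $y_0=j_{0,1}^2/4$ and $\partial_\rho x_\rho|_{\rho=0}=x_0y_0$, so that
$$I(\eps)=\Big(\frac{j_{0,1}^2}4-1\Big)\frac{\eps^2}{4\pi^2}+O(\eps^4).$$

Two questions are not answered here. When $\sqrt g\ll n=O(g)$ and $\eps$ is fixed, Theorem~\ref{T1} determines $\log\PP_{g,n}(\sys\ge\eps)$ only up to a factor $1+O(\eps)$, and we have not computed the exact rate. For $\eps>\eps_*$, short geodesics may intersect, and our results give only the upper bound $\exp(-\Lambda_{g,n}\eps_*^2)$.

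\end{document}
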